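\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,url}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\def\step#1{\smallskip\noindent\emph{#1}:}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\diag}{diag}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sP}{\mathsf P}
\newcommand{\sB}{\mathsf B}
\newcommand{\sL}{\mathsf L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
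\newcommand{\HS}{\mathrm{HS}}

\title[Conductivity of disordered harmonic crystals]{Diffusion of long waves and the breakdown of Fourier's law in disordered harmonic crystals with fixed boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study harmonic crystals of side $N$ in dimensions $d=2,3$ with independent random masses and Langevin reservoirs on two opposite faces. For fixed boundaries, the conductivity was predicted to stay finite when $d=3$ and to vanish when $d=2$. We prove that it diverges almost surely, at least like $N^{1/(d+3)}$. The divergence is caused by waves that are scattered many times, and we prove Ohm's law for these waves on every polynomial length scale. It follows that the frequencies below any small negative power of $N$ contribute a conductivity of exact order $N^{1/(d+3)}$ for fixed boundaries and $N^{1/(d+1)}$ for free boundaries. For a class of crystals whose atoms also carry an arbitrarily light internal oscillator we control all frequencies, and these are then the exact orders of the mean conductivity.
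\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fourier's law asserts that the thermal conductivity $\kappa_N$ of a sample of side $N$ has a finite positive limit. For the ordered harmonic chain it fails, since $\kappa_N$ grows linearly \cite{RLL67}. It is an old question whether a less regular harmonic system can do better, see \cite{BLR00,Dha08}. Becker, Menegaki and Yu \cite{BMY23} raise this question for interactions of longer range, after showing that such interactions change the spectral gap. The classical candidate is isotopic disorder, whose effect on the gap is studied in \cite{BM22}. This article is about its effect on the conductivity.

In one dimension the answer is known. For random masses, $\kappa_N$ is of order $N^{1/2}$ with free boundaries \cite{RG71,Ver79} and of order $N^{-1/2}$ with fixed boundaries \cite{CL71,AH11}. The proofs use products of $2\times 2$ matrices. In higher dimensions we know only of heuristic and numerical studies. The most detailed one is by Chaudhuri, Kundu, Roy, Dhar, Lebowitz and Spohn \cite{CKR10,KCR10}. For free boundaries they recover the order $N^{1/(d+1)}$ of kinetic theory. For fixed boundaries, which they consider the more realistic case, they predict
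\[
\kappa_N\sim(\log N)^{-1/2}\quad(d=2),\qquad \kappa_N\sim 1\quad(d=3),
\]
see \cite[(14), (16)]{CKR10}, although their simulations could not confirm the latter. The three-dimensional crystal would thus be a Hamiltonian system with normal heat conduction.

Our first main contribution is to disprove both predictions for fixed boundaries. The mechanism is as follows. A wave of small frequency $\omega$ has the Rayleigh mean free path $\omega^{-d-1}$. Per unit area, the bulk then has conductance $\omega^{-2}/N$. It is in series with two contacts, whose conductance is $\omega^{d-1}$ at a free boundary and $\omega^{d+1}$ at a fixed one. Hence one expects
\begin{equation}\label{eq:heur}
\kappa_N\approx\int_0^1\min\{N\omega^{d\mp1},\omega^{-2}\}\,d\omega ,
\end{equation}
which is of order $N^{1/(d+1)}$ and $N^{1/(d+3)}$, respectively.

For fixed boundaries, the waves that dominate \eqref{eq:heur} are scattered about $\omega^{-4}$ times before they leave. They are therefore beyond the range of homogenization \cite{DG23}, of the kinetic limit \cite{LS07}, and of the time scales reached for the Anderson model in \cite{ESY07,BDH25}. Absolutely continuous spectrum for the weakly disordered Anderson model in $d\ge3$ has recently been announced \cite{OAI26}, but the spectral type does not determine how a conductance depends on $N$. We prove two-sided bounds on the conductance of samples whose size is an arbitrary power of the wavelength.

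Our second main contribution is a class of harmonic crystals for which all frequencies can be controlled, so that the order of the full conductivity is determined. For mass disorder alone we do not prove a matching upper bound on the contribution of the high frequencies, see Remark \ref{rem:open}.

\subsection{Harmonic crystals with random masses}
Let $d\in\{2,3\}$ and $\Lambda=[N]\times(\ZZ/N\ZZ)^{d-1}$, where $[N]=\{1,\dots,N\}$. We write $P_L,P_R$ for the projections of $\ell^2(\Lambda)$ onto the faces $x_1=1$ and $x_1=N$, and $P=P_L+P_R$. With $\Delta$ the graph Laplacian of $\Lambda$, the energy is
\[
\sum_{x\in\Lambda}\frac{p_x^2}{2m_x}+\frac12\langle q,\Phi q\rangle,\qquad \Phi=-\Delta+\chi P .
\]
Here $\chi=0$ gives free (Neumann) and $\chi=1$ fixed (Dirichlet) boundaries. The masses $m_x$ are i.i.d., not constant, and take values in a compact subset of $(0,\infty)$. A mixture of two isotopes with any mass ratio is an example. The dynamics is
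\[
dq_x=\frac{p_x}{m_x}\,dt,\qquad dp_x=-(\Phi q)_x\,dt+P_{xx}\Big(-\gamma\frac{p_x}{m_x}\,dt+\sqrt{2\gamma T_x}\,dW_x\Big),
\]
where $\gamma>0$, the $W_x$ are independent Wiener processes, and $T_x$ equals $T_L$ on the left and $T_R$ on the right face.

For a potential $v$ and $\omega>0$ put
\[
G(v)=(\Phi-v-i\gamma\omega P)^{-1}.
\]
The stationary heat current is given by the standard formula \cite{CL71,DR06}, \cite[(6)]{CKR10}
\begin{equation}\label{eq:current}
J_N=\frac{T_L-T_R}{2\pi}\int_0^\infty\cT_N(\omega)\,d\omega,\qquad \cT_N(\omega)=4\gamma^2\omega^2\|P_RG(\omega^2m)P_L\|_{\HS}^2 .
\end{equation}
The contribution of a set $I$ of frequencies to the conductivity, and the conductivity itself, are
\[
\kappa_N(I)=\frac{N^{2-d}}{2\pi}\int_I\cT_N(\omega)\,d\omega,\qquad \kappa_N=\kappa_N((0,\infty))=\frac{N^{2-d}J_N}{T_L-T_R}.
\]

\subsection{Crystals with internal oscillators}\label{sec:int}
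In the second model a particle of mass $\mu>0$ is attached to each atom $x$ by a spring of stiffness $\mu\Omega_x^2$. There is still no noise or friction in the bulk. After eliminating the new particles, \eqref{eq:current} holds with $m_x$ replaced by
\begin{equation}\label{eq:effmass}
M_x(\omega)=m_x+\mu\,\frac{\Omega_x^2}{\Omega_x^2-\omega^2}.
\end{equation}
For this model we assume that $m_x$ has a density in $C_c^\infty(0,\infty)$ which is positive on a closed interval of length $2\mu$. The $\Omega_x>0$ are i.i.d., independent of the masses, with density proportional to $\Omega^s(1+\Omega)^{-s-2}$ for some $s\ge24$. The perturbation can be very weak, as $\mu$ may be arbitrarily small and $s$ arbitrarily large.

\subsection{Main results}
The two boundary conditions are distinguished by the exponent
\[
\beta=d+1+2\chi .
\]
We start with Ohm's law at a fixed frequency.

\begin{theo}[Ohm's law for long waves]\label{theo:ohm}
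There are constants $A,c,C>0$, depending only on $\gamma$ and the law of the masses, with the following property. Let $\theta,a>0$ and let $N$ be large enough. Then for every $\omega\in[AN^{-1/\beta},N^{-\theta}]$, with probability at least $1-N^{-a}$,
\[
c\,N^{d-2}\omega^{-2}\le\cT_N(\omega)\le C\,N^{d-2}\omega^{-2}.
\]
\end{theo}

\begin{theo}[Breakdown of Fourier's law]\label{theo:fourier}
There are $c,C>0$ such that for every $\theta\in(0,1/\beta)$, almost surely for all large $N$,
\[
c\,N^{1/\beta}\le\kappa_N((0,N^{-\theta}))\le C\,N^{1/\beta}.
\]
In particular, for fixed boundaries $\kappa_N\ge cN^{1/5}$ if $d=2$ and $\kappa_N\ge cN^{1/6}$ if $d=3$.
\end{theo}

\begin{theo}[Exact order of the conductivity]\label{theo:exact}
For the crystal with internal oscillators there are $c,C>0$ such that for all large $N$
\[
c\,N^{1/\beta}\le\EE\kappa_N\le C\,N^{1/\beta}.
\]
\end{theo}

\begin{rem}\label{rem:open}
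Without internal oscillators we do not prove $\kappa_N((N^{-\theta},\infty))\lesssim N^{1/\beta}$. At low temperature these frequencies are irrelevant. For quantum reservoirs at temperature $T$, the integrand defining $\kappa_N$ acquires the factor $(\omega/2T)^2/\sinh^2(\omega/2T)$, see \cite{DR06}. Since $\cT_N\lesssim N^{d-1}$, Theorem \ref{theo:ohm} and Lemma \ref{lemm:low} show that the full quantum conductivity of the crystal with mass disorder alone has exact order $N^{1/\beta}$, with high probability, if $N^{-1/\beta}\le T\le N^{-\theta}$.
\end{rem}

\begin{rem}
We compare the crystal with one in which every random mass is replaced by a fictitious reservoir. This is a resistor network. Such reservoirs go back to \cite{BRV70,But86}, see also \cite{BLL04}, and their relation to the coherent potential approximation is pointed out in \cite{ZVBT12}. We put the true masses back one at a time in random order. On average, each step is close to a Gaussian elimination in the network. We control the fluctuations by a matrix martingale, an idea taken from the analysis of randomized elimination by Kyng and Sachdeva \cite{KS16}. Flows that trade self-energy for disorder are used for band matrices in \cite{YY25}, and $\ell^4$ norms of the resolvent are central in \cite{BDH25}. Theorem \ref{theo:exact} also uses Lloyd's averaging \cite{Llo69}, the equivalence of one Cauchy site with one reservoir \cite{RK07}, and a concavity property related to Minami's lemma \cite{Min96}.
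\end{rem}

\smallsection{Notation}
By $f\lesssim g$ or $f=\mathcal O(g)$ we mean $|f|\le Cg$ with $C$ independent of $N$ and $\omega$, and $f\sim g$ stands for $f\lesssim g\lesssim f$. We always take $N$ large. An event has \emph{high probability} if it fails with probability $\mathcal O(N^{-a})$ for every $a$, uniformly in $\omega$. Functions are identified with multiplication operators, $e_x$ are the standard basis vectors, and $\circ$ is the entrywise product of matrices. Norms without subscript are $\ell^2$ norms or the associated operator norms.

\section{Disordered crystals as resistor networks}

\subsection{The transmission as a quadratic form}
Let $\Im v_x\ge0$ for all $x$, and write $G=G(v)$, $\Gamma=\Im v+\gamma\omega P$ and $\rho=\Im G$.

\begin{lemm}\label{lemm:ward}
The matrix $G$ exists and is symmetric, $\rho_{ww}>0$ for all $w$, and
\begin{equation}\label{eq:ward}
\rho=G\Gamma G^*=G^*\Gamma G,\qquad\|\Gamma^{1/2}G\Gamma^{1/2}\|\le1 .
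\end{equation}
\end{lemm}
\begin{proof}
A null vector $u$ of $\Phi-v-i\gamma\omega P$ has $\langle u,\Gamma u\rangle=0$, so it vanishes on the faces. The equation then makes it vanish layer by layer. The formulas for $\rho$ are resolvent identities. They give $gg^*=\Im g$ for $g=\Gamma^{1/2}G\Gamma^{1/2}$, so $\|g\|\le1$. If $\rho_{ww}=0$, then $Ge_w$ vanishes on both faces. Propagating from both sides to the layer of $w$ gives $Ge_w=0$, which is impossible.
\end{proof}

Let $X_x\in[0,1]$ be a fixed smooth function of $x_1/N$ which is $0$ for $x_1\le N/4$ and $1$ for $x_1\ge3N/4$. The matrix $K=[\Phi,X]$ is real and antisymmetric, and $GKG=[X,G]$. By \eqref{eq:ward},
\begin{equation}\label{eq:Q}
Q(v):=\tr(\rho K\rho K^T)=\|\Gamma^{1/2}GKG\Gamma^{1/2}\|_{\HS}^2=\sum_{x,y}\Gamma_x\Gamma_y|G_{xy}|^2(X_x-X_y)^2 .
\end{equation}
We have $Q\le N^d$ and $\cT_N(\omega)=2Q(\omega^2m)\lesssim N^{d-1}$. If $h$ is added to the potential at one site $w$, then $G$ changes to
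\begin{equation}\label{eq:rankone}
G+t\,uu^T,\qquad u=Ge_w,\qquad t=\frac h{1-hG_{ww}} .
\end{equation}

\subsection{Removing the reservoirs}\label{sec:compare}
In this subsection $\Lambda$ can be any set with at most $N^3$ points, and $X$ any function on it with values in $[0,1]$. Let $H$ be real symmetric, let $\Gamma\ge0$ be diagonal, and let $U_0\subset\Lambda$. Let $\xi_w$ be i.i.d. real variables with mean $0$, variance $1$ and $|\xi_w|\lesssim1$. Given $\lambda>0$ and $\fm\in\mathbb C$ with $\nu=\Im\fm>0$, define for $U\subset U_0$
\[
G^U=\big(H-i\Gamma-\lambda^2\fm\,1_U-\lambda\xi\,1_{U_0\setminus U}\big)^{-1}.
\]

The \emph{terminals} are the points $w\in U$, with weight $\eta_w=\lambda^2\nu$, and the points $b$ of a second copy of $\Lambda$, with weight $\eta_b=\Gamma_b$. We call the former \emph{probes} and the latter \emph{baths}. A real function $f$ on the terminals is \emph{admissible} if it is a multiple of $X$ on the baths. We put
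\[
\cE^U(f)=\frac12\sum_{a,b}\eta_a\eta_b|G^U_{ab}|^2(f_a-f_b)^2,\qquad\cC^U=\min\{\cE^U(f):f=X\text{ on the baths}\}.
\]
Thus $\cC^{U_0}$ is the conductance of a deterministic resistor network. For the crystal, $2\,\cC^{\emptyset}$ is the quantity \eqref{eq:Q}.

\begin{theo}[Comparison with the network]\label{theo:compare}
Let $\eps=N^{-c}$ for a fixed $c>0$. Assume that $G=G^{U_0}$ exists and that the following hold.
\begin{itemize}
\item[(i)] For $x\in U_0$ we have $|G_{xx}-\fm|\le\eps\nu$ and $\lambda^2\sum_{y\in U_0}|G_{xy}|^4\le\eps\nu^2$. Moreover $\lambda^2\|1_{U_0}(G\circ G)1_{U_0}\|\le\eps$.
\item[(ii)] $\cC^{U_0}\ge\eps^{-1}$, and for all $F\in\RR^{U_0}$ and all $f$ vanishing on the baths
\[
\langle F,f\rangle^2\lesssim\big((\lambda\nu)^{-2}\|F\|^2+\eps\|F\|_1^2\big)\,\cE^{U_0}(f).
\]
\end{itemize}
Then $|\cC^\emptyset/\cC^{U_0}-1|\le\eps^{1/20}$ with high probability.
\end{theo}

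\begin{proof}
\step{Step 1 - The elimination process}
Multiplying $(G^U)^{-1}$ by $\nu$ replaces $(\lambda,\fm)$ by $(\lambda\nu,\fm/\nu)$ and leaves $\cE^U$ unchanged. So we may assume $\nu=1$. Put $\delta=\eps^{1/4}$. By (i), $\lambda\le\lambda|\fm|^2\lesssim\delta^2$.

Starting from $U_0$, we repeatedly remove a uniformly chosen point $w$ of the current set $U$ and reveal $\xi_w$. We drop the superscript $U$ and mark initial values by a subscript $0$. For $x,y\in U$ let
\[
\sP_{xy}=\lambda^2|G_{xy}|^2,\quad\sB_{xy}=\lambda^2G_{xy}^2,\quad q_x=\lambda^2\sum_{y\in U}|G_{xy}|^4,\quad z_x=G_{xx}-\fm .
\]
We also define a quadratic form $\widetilde\cE$ on the admissible functions of the initial network. It starts at $\cE_0$, and its increment when $w$ is removed is
\begin{equation}\label{eq:incr}
\cE^{U\setminus\{w\}}(f)-\min_{f_w}\cE^U(f).
\end{equation}
Then $\widetilde\cE-\cE$ is a sum of squares, one for each removed probe $w$. This square vanishes when $f_w$ is a certain average of the values at the terminals remaining after the removal of $w$. Hence $\cE$ is the minimum of $\widetilde\cE$ over the values at the removed probes.

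We claim that with high probability, at all times and for all $x\in U$,
\begin{equation}\label{eq:boot}
q_x\le\delta,\qquad|z_x|\le\delta^{1/3},\qquad\|\sB\|\le\delta^{1/5},\qquad|\widetilde\cE-\cE_0|\le\delta^{1/5}\cE_0 .
\end{equation}
At $U=\emptyset$ the last inequality gives the theorem. We stop the process when \eqref{eq:boot} first fails. Every step then starts from a state satisfying \eqref{eq:boot}, and it suffices to show that \eqref{eq:boot} still holds at the final time.

Let $Z_w$ be the increment of a scalar or of a matrix when $w$ is removed, and let $\EE_\xi$ be the expectation over $\xi_w$. We call $\sum_{w\in U}\EE_\xi Z_w$ the \emph{drift}. We say that the increments have \emph{size} $b$ if
\[
\sum_{w\in U}\sup_{\xi_w}\|Z_wf\|^2\lesssim b^2\|f\|^2
\]
for all $f$, and likewise for $Z_w^*$. The conditional mean of a step is the drift divided by $|U|$, and $\sum1/|U|\lesssim\log N$. By Lemma \ref{lemm:freedman}, with high probability the martingale part of the process is $\mathcal O(b\log^2N)$ at all times.

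\step{Step 2 - Consequences of \eqref{eq:boot}}
A step is given by \eqref{eq:rankone} with $h=\lambda\xi_w-\lambda^2\fm$. Since $|hG_{ww}|\lesssim\delta^2$, the new resolvent exists, and expanding $t$ gives
\begin{equation}\label{eq:t}
|t|\lesssim\lambda,\qquad\EE_\xi t=\lambda^2(z_w+\mathcal O(\delta^2)),\qquad\EE_\xi|t|^2=\lambda^2(1+\mathcal O(\delta^2)).
\end{equation}
As in \eqref{eq:ward}, we have $\Im G_{xy}=\sum_a\eta_aG_{xa}\overline{G_{ay}}$, and the matrix $(\sqrt{\eta_a\eta_b}\,G_{ab})$ is a contraction. In particular the rows of $\sP$ have sum at most $2$. For $Y=\sum_{w\in U}(\EE_\xi t)\,uu^T$ and $x,y\in U$ it follows that
\begin{equation}\label{eq:Y}
|Y_{xy}|\lesssim\delta^{1/3},\qquad\lambda^2\sum_{y\in U}|Y_{xy}|^2\lesssim\delta^{2/3}.
\end{equation}

Next, for $x\in U$ and every vector $\psi$ on the terminals,
\begin{equation}\label{eq:key}
\sum_{y\in U}\sP_{xy}\Big|\sum_aG_{ya}\sqrt{\eta_a}\,\psi_a\Big|^2\le\sqrt{2\delta}\,\|\psi\|^2 .
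\end{equation}
Indeed, the best constant is the norm of the Gram matrix $(\sP_{xy}^{1/2}\Im G_{yy'}\sP_{xy'}^{1/2})_{y,y'}$. Its squared Hilbert--Schmidt norm is at most $2\delta$, because $\sum_{y'}\sP_{xy'}|G_{yy'}|^2\le\sqrt{q_xq_y}$.

Finally we show that
\begin{equation}\label{eq:mix}
(\sP^3)_{xx}\lesssim\lambda^2\delta^{6/5}.
\end{equation}
For $f$ vanishing on the baths, $\cE(f)=\lambda^2\langle f,\sL f\rangle$ with $\sL=1+\Im z-\sP$. Let $F=\sP e_x$, extended by zero to $U_0$. Then $\|F\|_1\le2$ and $\|F\|^2\le\lambda^2\delta$. By (i), the vector $F'=(1-\sL_0)F$ has $\|F'\|_1\lesssim1$ and $\|F'\|\lesssim\lambda\sqrt\eps$. Using (ii) for $F'$,
\[
\langle F,\sL_0^{-1}F\rangle=\|F\|^2+\langle F,F'\rangle+\langle F',\sL_0^{-1}F'\rangle\le\|F\|^2+\mathcal O(\lambda^2\delta^2).
\]
By Step 1, $\langle F,\sL^{-1}F\rangle$ is the supremum of $\lambda^2\langle F,f\rangle^2/\widetilde\cE(f)$ over $f$ vanishing on the baths. It is therefore at most $(1-\delta^{1/5})^{-1}\langle F,\sL_0^{-1}F\rangle$. Since $\sL^{-1}\ge2-\sL\ge1-\delta^{1/3}+\sP$, we obtain
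\[
\langle F,\sP F\rangle\lesssim\delta^{1/5}\|F\|^2+\lambda^2\delta^2,
\]
which gives \eqref{eq:mix}.

\step{Step 3 - The quantities $q_x$}
Dropping $w$ from the sum defining $q_x$ only decreases it. So it is enough to follow the change of $G$, which produces the increment
\[
4\Re(tG_{xw}a_w)+\mathcal O(\sP_{xw}b_w+\delta\,\sP_{xw}^2),
\]
where
\[
a_w=\lambda^2\sum_{y\in U}|G_{xy}|^2\overline{G_{xy}}G_{wy},\qquad b_w=\lambda^{-2}(\sP^2)_{xw}.
\]
We have $|a_w|^2\le\delta b_w$. By \eqref{eq:mix} the error terms sum over $w$ to $\mathcal O(\delta^{6/5})$, and the increments have size $\delta^{11/10}$. The drift of the first term is $4\Re\lambda^2\sum_y|G_{xy}|^2\overline{G_{xy}}Y_{xy}$. By H\"older's inequality and \eqref{eq:Y} it is $\mathcal O(\delta^{3/4+1/3})$. Hence, as long as $x\in U$,
\[
q_x\le\eps+\mathcal O(\delta^{13/12}\log^2N)<\delta .
\]

\step{Step 4 - The matrix $\sB$ and the vector $z$}
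On $U\times U$ the increment of $\sB$ is
\[
2t\lambda^2\diag(u)\,G\,\diag(u)+\lambda^{-2}t^2(\sB e_w)(\sB e_w)^T .
\]
By \eqref{eq:key}, the first term maps $f$ to a vector of squared norm $\mathcal O(\sqrt\delta)\sum_y\sP_{wy}|f_y|^2$. So it has size $\delta^{1/4}$. Its drift $2\lambda^2G\circ Y$ has norm $\mathcal O(\delta^{1/3})$, by \eqref{eq:Y} and the Schur test. The second term has size $\delta^{1/2}$, because $\|\sB e_w\|^2=\lambda^2q_w$, and its drift is $\mathcal O(\|\sB\|^2)$. The current $\sB$ is a submatrix of $\sB_0$ plus all increments. Therefore
\[
\|\sB\|\le\eps+\mathcal O(\delta^{1/4}\log^2N)<\delta^{1/5}.
\]

The increments $tG_{xw}^2$ of $z_x$ have size $\delta^{1/2}$ and drift $(\sB z)_x+\mathcal O(\delta^2)$. Fix $p\ge2$, independent of $N$, with $N^{3/p}\le\delta^{-1/12}$. The rows of $\sB$ have $\ell^1$ norm at most $2$, so interpolation gives $\|\sB\|_{p\to p}\le2\delta^{2/(5p)}$. If $z_*$ is the maximum of $\|z\|_{\ell^p(U)}$ over all times, then
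\[
z_*\lesssim N^{3/p}\delta^{1/2}\log^2N+z_*\,\delta^{2/(5p)}\log N .
\]
Hence $z_*\lesssim\delta^{5/12}\log^2N$, and $|z_x|<\delta^{1/3}$.

\step{Step 5 - The form $\widetilde\cE$}
In this step $a,b$ run over the terminals other than the probe $w$. Put $n_a=\eta_a|u_a|^2$, so that
\[
n:=\sum_an_a=\Im G_{ww}-\lambda^2|G_{ww}|^2=1+\mathcal O(\delta^{1/3}).
\]
Let $\tilde f$ be $f$ minus its average with weights $n_a$, and let $V_w(f)=\sum_an_a\tilde f_a^2$. The edges at $w$ contribute $\lambda^2\sum_an_a(f_a-f_w)^2$ to $\cE(f)$, with minimum $\lambda^2V_w(f)$. Thus
\begin{equation}\label{eq:V}
\lambda^2\sum_{w\in U}V_w(f)\le2\cE(f)\le4\cE_0(f).
\end{equation}
By \eqref{eq:rankone}, the increment \eqref{eq:incr} equals
\begin{equation}\label{eq:incr2}
2\Re\big(tI_w(f,f)\big)+(n|t|^2-\lambda^2)V_w(f).
\end{equation}
Here $I_w$ is the symmetric bilinear form given by
\[
I_w(f,g)=\sum_aF^w_ag_a,\qquad F_a^w=\eta_au_a\sum_b\eta_b\overline{G_{ab}}\,u_b\,(f_a-f_b).
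\]
We may replace $f$ by $\tilde f$ in $F^w$. The sum $\sum_b\eta_b\overline{G_{ab}}u_b=\Im u_a-\lambda^2\overline{u_a}G_{ww}$ has modulus at most $2|u_a|$. Together with the contraction property, this gives $\sum_a|F_a^w|^2/n_a\le9V_w(f)$. Since $\sum_aF_a^w=0$, we get
\begin{equation}\label{eq:F1}
|I_w(f,f)|\le3V_w(f),\qquad\|F^w\|_1^2\lesssim V_w(f).
\end{equation}
By \eqref{eq:t}, \eqref{eq:V} and \eqref{eq:F1}, the drift of $\widetilde\cE$ is $\mathcal O(\delta^{1/3})\cE_0$.

To find the size, we regard the increments as self-adjoint operators on the admissible functions with the inner product $\cE_0$. Every admissible function is the orthogonal sum of a function vanishing on the baths and a multiple of the minimizer for $\cC^{U_0}$. This minimizer has values in $[0,1]$. By (ii), the dual norm of any vector $F$ on the terminals therefore satisfies
\begin{equation}\label{eq:dual}
\lambda^2\|F\|_*^2\lesssim\|F\|_{\ell^2(U_0)}^2+\eps\lambda^2\|F\|_1^2 .
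\end{equation}
For a probe $y$ define $\psi^y_j=\sqrt{\eta_j}\,\overline{G_{yj}}(f_y-f_j)$ at all terminals $j$, including $w$. For $y\ne w$,
\[
F^w_y=\lambda^2G_{wy}\Big(\sum_jG_{wj}\sqrt{\eta_j}\,\psi_j^y-\lambda G_{ww}\psi_w^y\Big).
\]
We sum over $w$ first and use \eqref{eq:key} and $\lambda|G_{ww}|\lesssim\delta^2$. This gives
\[
\sum_{w\in U}\|F^w\|^2_{\ell^2(U)}\lesssim\sqrt\delta\,\lambda^2\sum_{y\in U}\|\psi^y\|^2\lesssim\sqrt\delta\,\cE_0(f).
\]
With \eqref{eq:V}, \eqref{eq:F1} and \eqref{eq:dual}, the first term of \eqref{eq:incr2} has size $\delta^{1/4}$.

The bilinear form of $V_w$ is represented by the vector $(n_a\tilde f_a)$. At probes, $n_y=\sP_{wy}\le\lambda\sqrt\delta$. So \eqref{eq:dual} gives $\lambda^4\|(n_a\tilde f_a)\|_*^2\lesssim\delta\lambda^2V_w(f)$, and the second term of \eqref{eq:incr2} has size $\delta^{1/2}$. We conclude that $|\widetilde\cE-\cE_0|\lesssim\delta^{1/4}\log^2N\,\cE_0$. This proves \eqref{eq:boot}.
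\end{proof}

\section{Ohm's law for long waves}

We now verify the hypotheses of Theorem \ref{theo:compare} for the crystal. Theorem \ref{theo:ohm} is the case $M=m$, $\sigma=0$ of the following statement.

\begin{prop}\label{prop:ohm}
Let $M_x$ be i.i.d. real variables, with a law that may depend on $\omega$, such that $|M_x|\lesssim1$ and $\EE M_x\sim\operatorname{Var}M_x\sim1$. Let $\sigma$ be deterministic with $0\le\sigma_x\le\omega^{d+3}$. If $A$ is large and $AN^{-1/\beta}\le\omega\le N^{-\theta}$, then with high probability
\[
Q(\omega^2M+i\sigma)\sim N^{d-2}\omega^{-2}.
\]
Neither $A$ nor the implied constants depend on $\theta$.
\end{prop}

We write $\omega^2M_x=\bar v+\lambda\xi_x$ with $\xi_x$ as in Section \ref{sec:compare}, so that $\bar v\sim\lambda\sim\omega^2$. We also set
\[
\ell=\omega^{-d-1},\qquad\tau=\omega^{2\chi},\qquad\vartheta=10^{-4},\qquad L=\lceil\omega^{-1-100\vartheta}\rceil .
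\]
Here $\ell$ is the mean free path and $\tau$ is the transparency of a contact. We have $N\ge A\ell/\tau$. Powers of $\log N$ are smaller than any negative power of $\omega$.

\subsection{The ordered crystal with absorption}
Consider
\[
R=(\Phi-\zeta-i\gamma\omega P)^{-1},\qquad\zeta=E+i\eta=\bar v+\lambda^2\fm,
\]
where $|\fm|\le\log^2N$ and $\nu=\Im\fm\sim\omega^{d-2}$. Thus $E\sim\omega^2$ and $\eta=\lambda^2\nu\sim\omega/\ell$. The transverse Fourier transform splits $R$ into $N\times N$ matrices $g_k$, with $k=(k_2,\dots,k_d)\in(\frac{2\pi}N\ZZ)^{d-1}$ taken in $(-\pi,\pi]^{d-1}$. We write $\av$ for the average over $k$.

Let $\varphi(k)=\sum_i4\sin^2(k_i/2)$, and define $\alpha=\alpha(k)$ by
\[
4\sin^2(\alpha/2)=\zeta-\varphi(k),\qquad0<\Re\alpha<\pi,\qquad\Im\alpha>0 .
\]
Then $|\sin\alpha|\sim|\alpha|\sim|\zeta-\varphi|^{1/2}$, $\Re\alpha\lesssim\omega$ and $\Re\alpha\,\Im\alpha\sim\eta$. In particular $\Im\alpha\gtrsim1/\ell$. Moreover $\Im\alpha\sim|\alpha|$ when $\varphi\ge E$. For $\eta\le t\lesssim\omega^2$, the proportion of $k$ with $|\varphi-E|\le t$ is $\mathcal O(\omega^{d-3}t)$, since $t/\omega\gtrsim1/N$. Summing dyadically, we get for $t\lesssim1$
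\begin{equation}\label{eq:av}
\av\big(|\alpha|^{-1}1_{|\alpha|\le t\omega}\big)\lesssim t\omega^{d-2},\quad\av|\alpha|^{-1}\lesssim\log N,\quad\av|\alpha|^{-2}\lesssim\omega^{d-3}\log N .
\end{equation}

We fix $\fm$ by the equation
\begin{equation}\label{eq:m}
\fm=\av\frac i{2\sin\alpha}.
\end{equation}
The right side is $\mathcal O(\log N)$, and each term has positive imaginary part. The modes $|k|\lesssim\omega$ contribute $\sim\omega^{d-2}$ to the imaginary part, and the others contribute $\mathcal O(\eta\omega^{d-4})=o(\omega^{d-2})$. For $A$ and $N$ large, the constants in the resulting bound do not depend on those in $\nu\sim\omega^{d-2}$. Hence Brouwer's theorem gives a solution of \eqref{eq:m} in the stated range.

The boundary condition for $g_k$ is $f_0=(1-\chi+i\gamma\omega)f_1$, and symmetrically at $N$. Solving the difference equation gives, for $j\le j'$,
\begin{equation}\label{eq:g}
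g_k(j,j')=\frac{ie^{i\alpha(j'-j)}}{2\sin\alpha}\,\frac{(1+re^{2i\alpha(j-1)})(1+re^{2i\alpha(N-j')})}{1-r^2e^{2i\alpha(N-1)}},\qquad r=\frac{\sin\alpha-b}{\sin\alpha+b},
\end{equation}
where $b=\gamma\omega+i\chi-i(1-\cos\alpha)$. Both $\gamma\omega+i\chi$ and $\sin\alpha$ lie in the first quadrant, and $\Im\tan(\alpha/2)>0$. So $\Re(b/\sin\alpha)\ge0$, which implies
\[
|r|\le1,\qquad|1+r|\sim\frac{|\alpha|}{|\alpha|+\omega+\chi},\qquad|\partial_\alpha r|\lesssim|\alpha|^{-1}.
\]
With $d_j=\min(j-1,N-j)$ we deduce, for all $j,j'$,
\begin{equation}\label{eq:gbound}
|g_k(j,j')|\lesssim\min\big\{|\alpha|^{-1},\,d_j+(\omega+\chi)^{-1}\big\}\,e^{-|j-j'|\Im\alpha}.
\end{equation}
In particular $\sum_{j'}|g_k(j,j')|^2$ is $\mathcal O(\eta^{-1}|\alpha|^{-1})$, and it is $\mathcal O(|\alpha|^{-3})$ if $\varphi\ge E$. By \eqref{eq:av},
\begin{equation}\label{eq:Rbasic}
|R_{xy}|\lesssim\log N,\qquad\eta\|Re_x\|^2\lesssim\nu .
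\end{equation}
If $\varphi\le E/2$ and $j\le\ell$, then \eqref{eq:g} gives $|g_k(1,j)|\gtrsim(\omega+\chi)^{-1}$. Therefore
\begin{equation}\label{eq:contact}
\omega\|P_LRe_x\|^2\gtrsim\tau\nu\qquad\text{for }x_1\le\ell,
\end{equation}
and similarly at the right face.

Let $\cS=\{x:d_{x_1}<L\}$ be the boundary layer and $U_0=\Lambda\setminus\cS$. Let $\cK=\{k:\varphi(k)\le E-\omega^{2+2\vartheta}\}$. We denote by $R^\circ$ the part of $R$ obtained by keeping $g_k(j,j')$ only for $k\in\cK$ and $L\le|j-j'|\le\ell\log^2N$.

\begin{lemm}[Dispersion]\label{lemm:disp}
For $x\in U_0$ we have $|R_{xx}-\fm|\lesssim\omega^\vartheta\nu$. For all $x$,
\[
\lambda^2\sum_y|R_{xy}|^4\lesssim\omega^\vartheta\nu^2,\qquad\eta\|(R-R^\circ)e_x\|^2\lesssim\omega^\vartheta\nu,\qquad\lambda^2\|R^\circ\circ R^\circ\|\lesssim\omega^\vartheta .
\]
\end{lemm}
\begin{proof}
Expanding \eqref{eq:g} gives
\begin{equation}\label{eq:paths}
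g_k(j,j')=\frac i{2\sin\alpha}\sum r^ne^{i\alpha D}.
\end{equation}
The sum is over the billiard paths from $j$ to $j'$ in $[1,N]$, with length $D$ and $n$ reflections. Paths with $D>\ell\log^2N$ contribute less than any power of $1/N$. There are $\mathcal O(\log^2N)$ other paths, and they have $n\lesssim\log^2N$.

On $\cK$ let $\alpha_0>0$ be the value of $\alpha$ for $\eta=0$. Its second derivative in $k_2$ satisfies
\[
\omega^{-1}\lesssim-\partial^2\alpha_0=\frac{\cos k_2+\cos\alpha_0\,(\partial\alpha_0)^2}{\sin\alpha_0}\lesssim\omega^{-1-3\vartheta}.
\]
Also $|\partial\alpha|\lesssim\omega^{-\vartheta}$ and $|\partial(\alpha-\alpha_0)|\lesssim\eta\omega^{-2-3\vartheta}$. So the amplitude $r^ne^{i(\alpha-\alpha_0)D}/\sin\alpha$ has supremum and total variation in $k_2$ of order at most $\omega^{-1-5\vartheta}$.

Let $L\le D\le\ell\log^2N$. We apply Lemma \ref{lemm:vdc} to the phase $D\alpha_0+k\cdot y$ in the variable $Nk_2/2\pi$, with $\kappa\sim D/(\omega N^2)$. It bounds the exponential sum over any interval in $\cK$ by $\mathcal O(\omega^{50\vartheta}\cdot\omega N)$. The same holds for the phase $D\alpha_0(k)+D'\alpha_0(h-k)$ on $\cK\cap(h-\cK)$, since both terms are concave. Summation by parts gives the following two bounds. The modes in $\cK$ and the paths with $D\ge L$ contribute $\mathcal O(\omega^{30\vartheta}\nu)$ to any entry of $R$. Moreover
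\begin{equation}\label{eq:gg}
\av\big(1_{\cK\cap(h-\cK)}\,g_k(j,j')g_{h-k}(j,j')\big)=\mathcal O(\omega^{d-3+30\vartheta})\qquad\text{if }|j-j'|\ge L .
\end{equation}
The left side of \eqref{eq:gg}, restricted to $|j-j'|\le\ell\log^2N$, is the fibre of $R^\circ\circ R^\circ$ at momentum $h$. As $\lambda^2\omega^{d-3}\ell\sim1$, the Schur test gives the last claim.

For $k\notin\cK$, either $|\alpha|\lesssim\omega^{1+\vartheta}$ or $\Im\alpha\sim|\alpha|\ge\omega^{1+\vartheta}$. By \eqref{eq:av}, modes of the first kind contribute $\mathcal O(\omega^\vartheta\nu)$ to any entry of $R$ and to $\eta\|Re_x\|^2$. Modes of the second kind are negligible on paths with $D\ge L$. With \eqref{eq:m} this proves the claim about $R_{xx}$, and shows that $|R_{xy}|\lesssim\omega^\vartheta\nu$ for $|x_1-y_1|\ge L$.

Modes of the second kind contribute $\mathcal O(\nu\omega^{-2-3\vartheta})$ to $\|Re_x\|^2$. The sites with $|x_1-y_1|<L$ contribute $\mathcal O(L\omega^{d-3}\log N)$. Both are much smaller than $\omega^\vartheta\nu/\eta$, which gives the bound on $R-R^\circ$. Finally, by \eqref{eq:Rbasic},
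\[
\lambda^2\nu^{-2}\sum_y|R_{xy}|^4\lesssim\omega^{2\vartheta}+\lambda^2\nu^{-2}L\omega^{d-3}\log^3N\lesssim\omega^{2\vartheta}+\omega^{4-d-100\vartheta}\log^3N .\qedhere
\]
\end{proof}

\subsection{The boundary layer}
We place no probes in $\cS$, and keep the true masses there. Put
\[
v^0=\bar v+i\sigma+\lambda\xi1_\cS+\lambda^2\fm1_{U_0},\qquad G=G(v^0).
\]
This is $G^{U_0}$ for $H=\Phi-\bar v-\lambda\xi1_\cS$ and $\Gamma=\gamma\omega P+\sigma$.

\begin{lemm}\label{lemm:layer}
With high probability over $(\xi_x)_{x\in\cS}$, for all $x,y\in\Lambda$,
\[
|G_{xy}-R_{xy}|\lesssim\omega^{1/6}\nu,\quad\eta\|(G-R)e_x\|^2\lesssim\omega^{1/3}\nu,\quad\omega\|P(G-R)e_x\|^2\lesssim\omega^{1/3}\tau\nu .
\]
\end{lemm}
\begin{proof}
We have $G=(R^{-1}-W)^{-1}$ with $W=(\lambda\xi-\lambda^2\fm)1_\cS+i\sigma$. Let $\nabla$ be the gradient along the edges inside $\cS$, and put
\[
\cI u=(\omega1_\cS u,\ \omega^{1/2}\nabla u,\ \eta^{1/2}u).
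\]
Partition $\cS$ into boxes with sides $\sim\omega^{-1/4}$. By Hoeffding's inequality, with high probability the mean of $\xi$ on every box is $\mathcal O(\omega^{1/4}\log N)$. The $\ell^1$ Poincar\'e inequality on the boxes then gives
\[
\Big|\sum_{x\in\cS}\xi_xu_xu'_x\Big|\lesssim\omega^{1/4}\log N\,\|1_\cS uu'\|_1+\omega^{-1/4}\|\nabla(uu')\|_1 .
\]
Since $\sigma\lesssim\omega\eta$, it follows that $|u^TWu'|\le\omega^{1/5}\|\cI u\|\|\cI u'\|$. So $W=\cI^T\widetilde W\cI$ with $\|\widetilde W\|\le\omega^{1/5}$.

We claim that
\begin{equation}\label{eq:I}
\|\cI R\cI^T\|+\nu^{-1}\|\cI Re_x\|^2+\eta\|\cI R\|^2+\omega\tau^{-1}\|\cI RP\|^2\lesssim(\omega L)^3 .
\end{equation}
All four terms are computed on the fibres. By \eqref{eq:g}, \eqref{eq:gbound} and $|k|\lesssim\omega+|\alpha|$, the kernels of $1_\cS R$ and $\nabla R$ are bounded by multiples of
\[
\min(L,|\alpha|^{-1})\,e^{-|j-j'|\Im\alpha}\qquad\text{and}\qquad\omega L\,e^{-|j-j'|\Im\alpha}.
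\]
There are $2L$ layers in $\cS$, and $\Im\alpha\gtrsim1/\ell$. Taking Hilbert--Schmidt norms on each fibre, we get
\[
\|1_\cS R1_\cS\|\lesssim L^2,\quad\|\nabla R1_\cS\|\lesssim\omega L^2,\quad\|1_\cS R\|^2\lesssim L^3\ell,\quad\|\nabla R\|^2\lesssim\omega^2L^3\ell .
\]
Together with $\|R\|\le1/\eta$ and $\|\nabla\|\lesssim1$, this bounds the first and third terms of \eqref{eq:I}.

For the second term we use \eqref{eq:Rbasic} for the last component of $\cI$. In the other two components, the modes $|k|\lesssim\omega$ give $\mathcal O(\omega^{d-1}\cdot\omega^2L^3)$. On the remaining modes $\Im\alpha\sim|k|$, and we average $\omega^2|k|^{-3}+\omega(\omega L)^2|k|^{-1}$. Both results are $\mathcal O((\omega L)^3\nu)$.

For the fourth term, \eqref{eq:g} shows that the kernel of $RP_L$ is at most a multiple of $(|\alpha|+\omega+\chi)^{-1}e^{-(j-1)\Im\alpha}$, and that a gradient costs a factor $\omega+|\alpha|$. Summing the squares over $j$ gives $\mathcal O(L\tau)$ for each component of $\cI$. The right face is the same. This proves \eqref{eq:I}.

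Since $\omega^{1/5}(\omega L)^3\le\omega^{1/6}$, we can sum the Neumann series:
\[
G-R=(\cI R)^T\,\widetilde W(1-\cI R\cI^T\widetilde W)^{-1}\,\cI R .
\]
The three estimates now follow from \eqref{eq:I}.
\end{proof}

From now on we fix $(\xi_x)_{x\in\cS}$ in the event of Lemma \ref{lemm:layer}.

\subsection{The network at the scale of the mean free path}
The next lemma says that two probes within a mean free path of each other have many common neighbours.

\begin{lemm}\label{lemm:overlap}
Let $A$ be large, and let $x,x'\in U_0$ with $|x-x'|_\infty\le\ell$. There are $\gtrsim\ell^d$ points $y\in U_0$ at which both $|G_{xy}|^2$ and $|G_{x'y}|^2$ are $\gtrsim\nu\eta^{-1}\ell^{-d}$.
\end{lemm}
\begin{proof}
By symmetry we may assume $x_1\le(N+1)/2$. Let $\square=x+[3\ell,4\ell]^d$ and $z\in\{x,x'\}$, so that $y-z\in[2\ell,5\ell]^d$ for $y\in\square$. It suffices to prove the bound for $G_{zy}$ on $80\%$ of $\square$.

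Let $B$ be a large constant, and take $A$ large depending on $B$. In \eqref{eq:paths} we keep the direct path and, if $z_1\le B\ell$, the path reflected once at the left face. We also insert a smooth cutoff in $p=k/\sqrt E$ which is $1$ for $|p|\le1-2/B$ and $0$ for $|p|\ge1-1/B$. Call the result $R'_{zy}$. The discarded paths have $D\ge B\ell$. The discarded modes have either $|\alpha|\lesssim\omega B^{-1/2}$ or $\Im\alpha\gtrsim\omega B^{-1/2}$. By Plancherel's identity, \eqref{eq:av} and Lemma \ref{lemm:layer},
\begin{equation}\label{eq:rest}
\eta\sum_{y\in\square}|G_{zy}-R'_{zy}|^2\lesssim B^{-1/2}\nu .
\end{equation}

We evaluate $R'_{zy}$ by Poisson summation and stationary phase \cite[Theorems 7.7.1, 7.7.5]{Hor90}, with large parameter $\sqrt E\,\ell\sim\omega^{-d}$. On the support of the cutoff, $\alpha_0/\sqrt E$ tends to $\sqrt{1-|p|^2}$ in $C^\infty$, and the amplitudes $\sqrt E\,r^ne^{i(\alpha-\alpha_0)D}/\sin\alpha$ are bounded in $C^\infty$. Let $y_\perp$ be the transverse part of $y-z$. Since $N\ge A\ell$, the nontrivial periodic translates of $y_\perp$ give no critical point and are negligible. For $y_\perp$ itself, a path of length $D$ has one nondegenerate critical point $p(D)$. As a function of $(D,y_\perp)/\ell$, it tends in $C^\infty$ to $y_\perp/|(D,y_\perp)|$, where the cutoff equals $1$. Hence
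\[
R'_{zy}=\nu(\omega\ell)^{(1-d)/2}\big(a_1(y)e^{i\psi_1(y)}+a_2(y)e^{i\psi_2(y)}+o(1)\big).
\]
Here $\psi_1,\psi_2$ are the critical values for the direct and the reflected path. The $a_i$ are uniformly Lipschitz functions of $y/\ell$, and $|a_1|\gtrsim1$ independently of $B$. If $z_1>B\ell$, then $a_2=0$.

Otherwise the two lengths differ by $2(z_1-1)\ge2L$. The derivative of $\psi_i$ in $y_2$ is $\sqrt E$ times the corresponding component of the critical point. So $\partial_{y_2}(\psi_1-\psi_2)$ has constant sign and is of order $\omega\min(1,z_1/\ell)$, with constants independent of $B$. One period of $e^{i(\psi_1-\psi_2)}$ in $y_2$ therefore contains $\gtrsim1/\omega$ lattice points and has length $o(\ell)$. On it the $a_i$ are constant up to $o(1)$. For small $t$, the angles $\psi$ with $|a_1+a_2e^{i\psi}|\le t|a_1|$ form an arc of length $\mathcal O(t)$.

In both cases $|R'_{zy}|^2\ge c\,\nu^2(\omega\ell)^{1-d}$ on $90\%$ of $\square$, with $c>0$ independent of $B$. Since $\nu^2(\omega\ell)^{1-d}\sim\nu\eta^{-1}\ell^{-d}$, the lemma follows from \eqref{eq:rest} and Chebyshev's inequality once $B$ is large.
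\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ohm}]
We apply Theorem \ref{theo:compare} with $\eps=N^{-\theta\vartheta/3}$.

\step{Step 1 - Hypothesis (i)}
The first two bounds follow from Lemmas \ref{lemm:disp} and \ref{lemm:layer}. By the same lemmas and \eqref{eq:Rbasic}, the rows of the symmetric matrix $\lambda^2(G\circ G-R^\circ\circ R^\circ)$ have $\ell^1$ norm $\mathcal O(\omega^{\vartheta/2})$. The Schur test gives the third bound.

\step{Step 2 - Hypothesis (ii) and the lower bound}
For $x,x'$ as in Lemma \ref{lemm:overlap}, averaging over their common neighbours gives
\[
\eta\nu(f_x-f_{x'})^2\lesssim\eta^2\sum_{y\in U_0}\Big(|G_{xy}|^2(f_x-f_y)^2+|G_{x'y}|^2(f_{x'}-f_y)^2\Big).
\]
By \eqref{eq:contact} and Lemma \ref{lemm:layer}, each probe within distance $\ell$ of a face is joined to the baths on that face with total conductance $\gtrsim\eta\nu\tau$.

Partition $U_0$ into a grid of boxes with sides between $\ell/8$ and $\ell/2$, and let $\bar f$ denote the box averages of $f$. The two bounds imply, for admissible $f$,
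\begin{equation}\label{eq:coarse}
\cE^{U_0}(f)\gtrsim\eta\nu\|f-\bar f\|_{\ell^2(U_0)}^2+\eta\nu\ell^d\,\mathcal G(\bar f).
\end{equation}
Here $\mathcal G$ is the Dirichlet form of a $d$-dimensional grid of side $\sim n=N/\ell$ with unit conductances, whose two end layers are joined to the bath values by conductances $\tau\ge1/n$.

Keeping only the longitudinal edges of the grid gives
\[
\cC^{U_0}\gtrsim\eta\nu\ell^d\,\frac{n^{d-1}}{n+1/\tau}\sim N^{d-2}\omega^{-2}.
\]
Now let $f$ vanish on the baths. Some box in an end layer has $\bar f^{\,2}\lesssim\mathcal G/(\tau n^{d-1})\le\mathcal G$. The effective resistance between two vertices of the grid is $\mathcal O(\log n)$. Hence $\|\bar f\|_\infty^2\lesssim\mathcal G(\bar f)\log N$. We insert this and \eqref{eq:coarse} into
\[
|\langle F,f\rangle|\le\|F\|\|f-\bar f\|+\|F\|_1\|\bar f\|_\infty .
\]
Since $\eta\nu=(\lambda\nu)^2$ and $\eta\nu\ell^d\sim\omega^{-d(d-1)}$, hypothesis (ii) follows.

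\step{Step 3 - The upper bound}
The choice $f=X$ gives $2\,\cC^{U_0}\le Q(v^0)$. The matrix $K$ is supported in $U_0$, and $\|1_{U_0}\rho1_{U_0}\|\le1/\eta$ by \eqref{eq:ward}. Also $K^TK\lesssim N^{-2}\Phi+N^{-4}$. Thus
\[
Q(v^0)\lesssim\eta^{-1}\big(N^{-2}\tr(\Phi\rho)+N^{-4}\tr\rho\big).
\]
We have $\rho_{xx}\le2\nu$ on $U_0$ and $|G_{xx}|\lesssim\log N$ everywhere. So $\tr\rho\lesssim\nu N^d$, and
\[
\tr(\Phi\rho)=\Im\tr\big((v^0+i\gamma\omega P)G\big)\lesssim\omega^2\nu N^d+(\eta N^d+\omega N^{d-1})\log N\lesssim\omega^dN^d .
\]
Hence $\cC^{U_0}\lesssim N^{d-2}\omega^{-2}$. As $Q(\omega^2M+i\sigma)=2\,\cC^\emptyset$, Theorem \ref{theo:compare} completes the proof.
\end{proof}

\section{The conductivity}

\subsection{Frequencies limited by the contacts}
Below the range of Theorem \ref{theo:ohm} a deterministic bound suffices. We use the notation \eqref{eq:effmass} for both models, with $\mu=0$ for mass disorder alone.

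\begin{lemm}\label{lemm:low}
Let $N^{-1/2}\le\varpi\le1$. If $\mu=0$, or if $\Omega_x\ge2\varpi$ for all $x$, then
\[
\kappa_N((0,\varpi))\lesssim N\varpi^{d+2\chi}.
\]
\end{lemm}
\begin{proof}
Let $\widetilde G(z)=(\Phi-z^2M(z)-i\gamma zP_R)^{-1}$, the resolvent with the left friction removed. For $z=\omega\in(0,\varpi]$ it exists as in Lemma \ref{lemm:ward}, and
\[
P_LG=(1-i\gamma\omega P_L\widetilde GP_L)^{-1}P_L\widetilde G .
\]
The inverse on the right is a contraction, because $\Im\widetilde G\ge0$. Therefore
\begin{equation}\label{eq:Tpsi}
\cT_N(\omega)\le4\gamma\omega\sum_{x_1=1}\psi_x^2,\qquad\psi_x^2:=\gamma\omega\|P_R\widetilde Ge_x\|^2=\Im\widetilde G_{xx}(\omega).
\end{equation}
Put $\Psi_x^2=\int_0^\varpi\psi_x^2\,\omega\,d\omega$.

The function $\Im\widetilde G_{xx}(z)$ is nonnegative and harmonic in the first quadrant. Seen from $z_0=\varpi e^{i\pi/3}$, harmonic measure has density $\gtrsim\omega\varpi^{-2}$ on $(0,\varpi)$. With the resolvent identity at $z_0$ this gives
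\[
\Psi_x^2\lesssim\varpi^2\Im\widetilde G_{xx}(z_0)\lesssim\varpi^4\|\widetilde G(z_0)e_x\|^2+\varpi^3\|P_R\widetilde G(z_0)e_x\|^2 .
\]
We have $\Re(-z_0^2M_x(z_0))\ge c\varpi^2$ and $\Re(-iz_0)>0$. Expanding in the off-diagonal part of $\Phi$ shows that $|\widetilde G_{xy}(z_0)|\le S_{xy}$, where $S=(\Phi+c\varpi^2)^{-1}$. Separation of variables gives
\[
\|Se_x\|^2\lesssim\varpi^{d-4},\qquad S_{xy}\lesssim\varpi^{-2}e^{-c'\varpi|x_1-y_1|},\qquad\sum_yS_{xy}\lesssim\varpi^{\chi-2}\ \text{ if }x_1=1 .
\]
Hence $\Psi_x^2\lesssim\varpi^d$ for $x_1\le N/2$, and $\Psi_x\lesssim1$ everywhere.

Away from the right face, the vector-valued function $x\mapsto P_R\widetilde G(\omega)e_x$ is annihilated by $\Phi-\omega^2M(\omega)$. By assumption $|M_x(\omega)|\lesssim1$. The triangle inequality gives
\[
(\Phi+c\varpi^2)\psi\le C(\varpi^2+P_R)\psi
\]
pointwise. We apply $S$, which has nonnegative entries, and take norms in $L^2(\omega\,d\omega)$. For $x_1=1$ the sites with $y_1>N/2$ are negligible, and we obtain $\Psi_x\lesssim\varpi^{\chi+d/2}$. Inserting this in \eqref{eq:Tpsi} proves the lemma.
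\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:fourier}]
Let $\varpi=AN^{-1/\beta}$. Lemma \ref{lemm:low} gives $\kappa_N((0,\varpi))\lesssim N^{1/\beta}$. Consider the set of $\omega\in[\varpi,N^{-\theta}]$ at which the bounds of Theorem \ref{theo:ohm} fail. Its expected measure is at most $N^{-20}$. By Markov's inequality and the Borel--Cantelli lemma, almost surely its measure is eventually at most $N^{-10}$. On this set we use $0\le\cT_N\lesssim N^{d-1}$. Hence
\[
\kappa_N((\varpi,N^{-\theta}))\sim\int_\varpi^{N^{-\theta}}\omega^{-2}\,d\omega\sim N^{1/\beta}.\qedhere
\]
\end{proof}

\subsection{All frequencies in the presence of internal oscillators}
Because of its pole, the effective mass \eqref{eq:effmass} has the tails of a Cauchy distribution. We show that, for the purpose of an upper bound, these tails may be exchanged for a small absorption.

\begin{proof}[Proof of Theorem \ref{theo:exact}]
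\step{Step 1 - Concavity in rank one directions}
Let $v,v'$ have nonnegative imaginary parts and differ only at $w$, and let $t,u$ be as in \eqref{eq:rankone}. Write $\sqrt t\,u=a+ib$ with real vectors $a,b$, so that $Z=\Im(tuu^T)=ab^T+ba^T$. As $K$ is antisymmetric,
\[
\tr(ZKZK^T)=-2(a^TKb)^2\le0 .
\]
Expanding the first expression in \eqref{eq:Q} therefore gives
\begin{equation}\label{eq:concave}
Q(v')\le Q(v)+2\Im\big(t\,u^TK\rho K^Tu\big).
\end{equation}
By \eqref{eq:ward} and $GKG=[X,G]$,
\begin{equation}\label{eq:Qw}
|u^TK\rho K^Tu|\le Q_w:=\sum_x\Gamma_x|G_{xw}|^2(X_x-X_w)^2,\qquad\sum_w\Gamma_wQ_w=Q(v).
\end{equation}

By Lemma \ref{lemm:ward}, $t$ is a bounded holomorphic function of $v'_w$ on the closed upper half-plane, and it vanishes at $v_w$. So $\EE t=0$ if $v'_w=\Re v_w+\mathsf c_w\Im v_w$ with a standard Cauchy variable $\mathsf c_w$. Taking independent $\mathsf c_w$ and applying \eqref{eq:concave} at one site after another, we get
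\begin{equation}\label{eq:cauchy}
\EE\,Q(\Re v+\mathsf c\,\Im v)\le Q(v).
\end{equation}

\step{Step 2 - The law of the effective mass}
Let $\mathscr C$ be the space of functions $F$ such that $(1+M^2)F(M)$ is smooth on the circle $\RR\cup\{\infty\}$. Real M\"obius maps act continuously on $\mathscr C$ by transport of densities. The Fourier multiplier $|D|$ also acts continuously. To see this, expand $F$ in the functions $(1+M^2)^{-1}\big(\frac{M-i}{M+i}\big)^n$. On these $|D|=\mp i\partial_M$ for $\pm n\ge1$, while $|D|(1+M^2)^{-1}=(1-M^2)(1+M^2)^{-2}$.

Fix $\phi\in C_c^\infty((0,\infty);[0,1])$ with $\phi=1$ on $[1/2,2]$. Given $\Omega_x$, we declare $x$ resonant with probability $\phi(\Omega_x/\omega)$. This splits the density of $M_x(\omega)$ as
\[
f=(1-\pi_\omega)f_0+\pi_\omega f_r,\qquad\pi_\omega\sim\min(\omega^{s+1},\omega^{-1}).
\]
The density $f_0$ of the non-resonant sites is bounded in $C_c^\infty(\RR)$, uniformly in $\omega$. For small $\omega$ it satisfies the assumptions of Proposition \ref{prop:ohm}.

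On resonant sites, the density of $\Omega^2/\omega^2$ is bounded in $C_c^\infty$ and bounded below on $[1/4,4]$. Hence $\Omega^2/(\Omega^2-\omega^2)$ has a density which is bounded in $\mathscr C$ and is $\gtrsim(1+M^2)^{-1}$ outside $(-1/3,4/3)$. The density of $m_x$ is positive on an interval of length $2\mu>5\mu/3$. It follows that $f_r$ is bounded in $\mathscr C$ and that $f_r\gtrsim(1+M^2)^{-1}$ on all of $\RR$.

For a small constant $c>0$ we can therefore write
\[
(1+c\pi_\omega|D|)^3f=(1-\pi_\omega)f_0+\pi_\omega f_1,
\]
where $f_1$ is a probability density, bounded in $\mathscr C$ uniformly in $\omega$. Let $\widetilde M_x$ be i.i.d. with this mixture as density. Let $\sigma_x$ be independent Gamma variables of shape $3$ and scale $\sigma_*=c\pi_\omega\omega^2$. Comparing characteristic functions, we see that $\omega^2\widetilde M_x+\sigma_x\mathsf c_x$ has the law of $\omega^2M_x(\omega)$. By \eqref{eq:cauchy},
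\begin{equation}\label{eq:absorb}
\EE\cT_N(\omega)\le2\,\EE\,Q(\omega^2\widetilde M+i\sigma).
\end{equation}

\step{Step 3 - High frequencies}
By \eqref{eq:ward} and \eqref{eq:Q}, $Q(\omega^2\widetilde M+i\sigma)\le\|\sigma^{-1/2}K\sigma^{-1/2}\|_{\HS}^2$. Hence $\EE\cT_N(\omega)\lesssim N^{d-2}\sigma_*^{-2}$, where $\sigma_*\sim\min(\omega^{s+3},\omega)$. With $\theta=1/(6(2s+6))$ we obtain
\begin{equation}\label{eq:high}
\EE\kappa_N((N^{-\theta},\infty))\lesssim N^{1/6}\le N^{1/\beta}.
\end{equation}

\step{Step 4 - Intermediate frequencies}
Let $\varpi=AN^{-1/\beta}\le\omega\le N^{-\theta}$. For $p\in[0,1]$ let $\EE_p$ be the expectation when the $\widetilde M_x$ have density $(1-p\pi_\omega)f_0+p\pi_\omega f_1$. We write $Q=Q(\omega^2\widetilde M+i\sigma)$. Then $\frac d{dp}\EE_pQ$ is $\pi_\omega$ times a sum over $w$. Its terms are the expected changes of $Q$ when a value $M$ at $w$, drawn from $f_0$, is replaced by a value $M'$ drawn from $f_1$.

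For this replacement,
\[
t=\frac{\omega^2}{(M'-M)^{-1}-\omega^2G_{ww}}.
\]
Given $M$, the density of $(M'-M)^{-1}$ is bounded in $\mathscr C$, so its Cauchy transform is bounded on the upper half-plane. Thus $\int tf_1(M')\,dM'=\mathcal O(\omega^2)$. Moreover $f_0$ is at most twice the density of $\widetilde M_w$. By \eqref{eq:concave} and \eqref{eq:Qw},
\[
\frac d{dp}\EE_pQ\le C\sigma_*\sum_w\EE_pQ_w .
\]

As a function of $\sigma_w$ alone, $Q_w$ is a multiple of $|G_{ww}|^2=|\zeta_w-i\sigma_w|^{-2}$ for some $\zeta_w$ with $\Im\zeta_w\le0$. So $\sigma_w^2Q_w$ is increasing in $\sigma_w$. The law of $\sigma_w$ weighted by $\sigma_w^{-2}$ is exponential with mean $\sigma_*$. Two increasing functions are positively correlated, and hence $\sigma_*\EE_pQ_w\le\EE_p(\sigma_wQ_w)$. With \eqref{eq:Qw} we get $\frac d{dp}\EE_pQ\le C\,\EE_pQ$, so that $\EE_1Q\lesssim\EE_0Q$.

With high probability $\max_x\sigma_x\le\omega^{d+3}$. Proposition \ref{prop:ohm} and $Q\le N^d$ then give $\EE_0Q\lesssim N^{d-2}\omega^{-2}$. By \eqref{eq:absorb},
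\begin{equation}\label{eq:mid}
\EE\kappa_N((\varpi,N^{-\theta}))\lesssim\varpi^{-1}\lesssim N^{1/\beta}.
\end{equation}

\step{Step 5 - Conclusion}
The probability that some $\Omega_x$ is below $2\varpi$ is $\mathcal O(N^{3-(s+1)/6})=o(1/N)$. On this event we use $\cT_N\lesssim N^{d-1}$, and otherwise Lemma \ref{lemm:low}. This gives $\EE\kappa_N((0,\varpi))\lesssim N^{1/\beta}$. With \eqref{eq:high} and \eqref{eq:mid}, the upper bound follows.

For $\omega\in[\varpi,2\varpi]$, the probability that some site is resonant is at most $N^d\pi_\omega=o(1)$. Conditioned on the complement, the effective masses are i.i.d. with density $f_0$. Proposition \ref{prop:ohm} gives $\EE\cT_N(\omega)\gtrsim N^{d-2}\omega^{-2}$. Integrating over $[\varpi,2\varpi]$ yields $\EE\kappa_N\gtrsim N^{1/\beta}$.
\end{proof}

\appendix
\section{Two standard estimates}

\begin{lemm}[Matrix Freedman inequality, {\cite[Corollary 1.3]{Tro11}}]\label{lemm:freedman}
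Let $Z_k$ be martingale differences with values in the $n\times n$ matrices, and let $\EE_{k-1}$ denote the conditional expectation given the past. Assume that almost surely $\|Z_k\|\le b$, and that $\sum_k\EE_{k-1}Z_kZ_k^*$ and $\sum_k\EE_{k-1}Z_k^*Z_k$ have norm at most $V$. Then for $t>0$
\[
\mathbb P\Big(\max_j\Big\|\sum_{k\le j}Z_k\Big\|\ge t\Big)\le2n\exp\Big(-\frac{t^2/2}{V+bt/3}\Big).
\]
\end{lemm}

\begin{lemm}[van der Corput, {\cite[Theorem 2.2]{GK91}}]\label{lemm:vdc}
Let $F$ be a real $C^2$ function on an interval $I$ with $0<\kappa\le|F''|\le a\kappa$. Then
\[
\Big|\sum_{n\in I\cap\ZZ}e^{iF(n)}\Big|\lesssim a(1+|I|)\,\kappa^{1/2}+\kappa^{-1/2}.
\]
\end{lemm}

\end{document}
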